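\documentclass[letterpaper]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{\mathbb{F}}
\newcommand{\dks}{{D$k$S}}
\newcommand{\nfi}{{NFI}}
\newcommand{\hfi}{{HFI}}
\newcommand{\mmsa}{{MMSA}}
\newcommand{\st}{$s$-$t$}

\begin{document}
\title{Polynomial Hardness for Hypergraph Flow Interdiction,\\
Monotone Satisfiability, and Target Set Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The evidence that flow interdiction and its relatives cannot be approximated within a polynomial factor has largely come from conjectures about Densest $k$-Subgraph.
For several of these problems we obtain such hardness assuming only $\mathrm{P}\neq\mathrm{NP}$.
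In a network of $N$ arcs, each with at most two tails, it is NP-hard to tell whether $B$ removals can stop the flow or whether $N^{1/5-\epsilon}B$ removals always leave almost all of it.
Thus the pseudoapproximation known for ordinary networks has no analogue once an arc may need two inputs.
The same reduction shows that Minimum Monotone Satisfying Assignment for circuits, Minimum Horn Deletion, and Target Set Selection are NP-hard to approximate within $N^{1/5-\epsilon}$.
To our knowledge, the best previous worst-case bounds were $N^{o(1)}$.
For monotone circuits with $n$ inputs, and for the directed Minimum Label Path problem with $n$ labels, we obtain the essentially optimal factor $n^{1-\epsilon}$.
The reductions are deterministic and do not use the PCP theorem.
\end{abstract}

\smallskip
\noindent{\small{\bf Keywords:} Flow interdiction, hardness of approximation, monotone circuits, target set selection}

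\section{Introduction}

Consider a supply network in which some steps of production need two ingredients.
We model it as a directed hypergraph with a source $s$ and a sink $t$, in which every arc has one head and one or two tails.
A unit of flow on an arc consumes a unit at each tail and delivers a unit to the head.
Arcs have capacities and removal costs.
In the \emph{Hypergraph Flow Interdiction (\hfi{})} problem an attacker removes arcs of total cost at most $B$ so as to minimize the flow that can reach $t$.
When every arc has one tail, this is the classical Network Flow Interdiction (\nfi{}) problem in a directed graph.

\nfi{} has long been known to be strongly NP-hard~\cite{phillips,wood}.
Chestnut and Zenklusen~\cite{cz} gave a $2(n-1)$-approximation algorithm for undirected graphs on $n$ vertices.
They also proved that an $\alpha(n)$-approximation for \nfi{} yields a $2\alpha(n^2)^2$-approximation for Densest $k$-Subgraph (\dks{}), and they pointed out how few inapproximability theorems exist for interdiction problems.
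This hardness depends on the budget being rigid.
For any $\epsilon>0$, the pseudoapproximation algorithm of Burch et al.~\cite{burch} spends at most $(1+\epsilon)B$ and leaves at most $1+1/\epsilon$ times the optimal flow.

The instances of Chestnut and Zenklusen ask, in effect, for the fewest vertices of a graph that span a prescribed number of edges.
This is a special case of the \emph{Minimum Monotone Satisfying Assignment (\mmsa{})} problem~\cite{abmp,gm}, which is to satisfy a circuit of AND and OR gates with as few true inputs as possible.
\mmsa{} is the general form of the question of how many components must be attacked to bring down a system in which failures propagate.
Minimum Horn Deletion~\cite{kstw} and Target Set Selection~\cite{chen} are versions of the same question.

For all of these problems there has been a wide gap between what is expected and what follows from $\mathrm{P}\neq\mathrm{NP}$.
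The best ratio known for \dks{} is $O(n^{1/4+\epsilon})$~\cite{bhaskara}, while NP-hardness of even a constant factor was announced only in 2026, see~\cite{rashkovits}.
Dinur and Safra~\cite{ds} showed that \mmsa{} instances of size $N$ are NP-hard to approximate within $2^{(\log N)^{1-o(1)}}$, and Chen~\cite{chen} proved a bound of $2^{(\log N)^{1-\epsilon}}$ for Target Set Selection under quasi-polynomial reductions.
These proofs rest on PCPs with small error.
Reaching NP-hardness of a polynomial factor that way calls for the Sliding Scale Conjecture~\cite{bglr}, which is open.
Polynomial lower bounds have instead been derived from average-case conjectures about planted dense subgraphs, by Charikar, Naamad, and Wirth~\cite{cnw} and by Chlamt\'a\v{c}, Makarychev, and Vakilian~\cite{cmv}.

We prove polynomial lower bounds assuming only $\mathrm{P}\neq\mathrm{NP}$.
Our main theorem says that an efficient attacker in \hfi{} may fail to make a noticeable dent in the flow even after multiplying the budget by $N^{1/5-\epsilon}$, although the original budget suffices to stop the flow.
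The reduction also gives the following NP-hardness factors, for every constant $\epsilon>0$.
\begin{center}
\begin{tabular}{l|l}
Problem & Factor\\\hline
\mmsa{}, $n$ inputs and size $N$ & $n^{1-\epsilon}$ and $N^{1/5-\epsilon}$\\
Minimum Horn Deletion, $N$ clauses & $N^{1/5-\epsilon}$\\
Target Set Selection, $N$ vertices & $N^{1/5-\epsilon}$\\
Smallest subgraph of minimum degree 3, $N$ vertices & $N^{1/6-\epsilon}$\\
Directed Minimum Label Path, $n$ labels & $n^{1-\epsilon}$
\end{tabular}
\end{center}
Taking all inputs, or all labels, is an $n$-approximation, so the two bounds in terms of $n$ are essentially tight.
We do not obtain new bounds for \dks{} itself or for \nfi{} in ordinary graphs.
Also, the exponent $1/2$ obtained for Target Set Selection in~\cite{cnw} from an average-case conjecture is larger than ours.

The closest earlier work is that of Umans~\cite{umans}, who used dispersers to prove polynomial hardness of finding a lightest input accepted by a circuit whose accepted set is monotone.
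His circuits may contain negations, so his result does not apply to the problems above.
We take from him the idea of encoding a witness by neighborhoods in an unbalanced bipartite graph, so that a small set contains few encodings.
Our contribution is a way to decode and check the witness without negations.
It uses a family of hash functions, one of which is injective on the relevant small set.
Marx~\cite{marx} used this device for the parameterized version of \mmsa{}.
We were also encouraged by the recent polynomial NP-hardness results for the closest vector and nearest codeword problems, due to OpenAI and strengthened by Song~\cite{song}, although we do not use them.

Section~\ref{sec: preliminaries} fixes notation and recalls the one external theorem that we need.
Section~\ref{sec: hardness} contains the reduction and the theorem on \hfi{}.
Section~\ref{sec: path} treats Minimum Label Path, and Section~\ref{sec: variants} the remaining problems.

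\section{Preliminaries}\label{sec: preliminaries}

A \emph{network} is a directed hypergraph $G=(V,E)$ with distinct vertices $s,t$ and capacities $u(e)\geq0$.
Each arc has one head and one or two tails, and no arc has head $s$ or tail $t$.
A \emph{flow} is a vector $x$ with $0\leq x(e)\leq u(e)$ such that, at every $v\notin\{s,t\}$, the arcs with head $v$ carry the same total as the arcs with $v$ among their tails; see~\cite{cgs}.
Its value is the total on the arcs with head $t$, and $\nu(G)$ denotes the maximum value.
\hfi{} asks for a set $R\subseteq E$ of cost at most $B$ that minimizes $\nu(G-R)$.

All of our networks are acyclic, meaning that the vertices can be ordered with every head after its tails.
The source is \emph{reachable}, and so is the head of any arc whose tails are all reachable.
Two observations follow by induction along the order.
An arc that carries flow has reachable tails, and any amount can be delivered to a vertex that is reachable through arcs of infinite capacity.
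Infinite capacities are only a convenience, since in our instances they can be replaced by integers with polynomially many bits.

A \emph{circuit} consists of inputs and of AND and OR gates of fan-in two, with no negations or constants.
Inputs and gates are called \emph{nodes}, and the size of the circuit is the number of nodes.
An AND or OR of $j$ terms abbreviates a tree of $j-1$ gates.
To evaluate the circuit \emph{under} a set $F$ of nodes, declare the nodes of $F$ true, declare all other inputs false, and compute all other gates as usual.
Notice that $F$ may contain gates.

We use the expanders of Guruswami, Umans, and Vadhan.
Let $q$ be a prime power, let $\ell,h,k$ be positive integers, and let $Q\in\F_q[X]$ be irreducible of degree $\ell$.
For $f\in\F_q[X]$ of degree less than $\ell$ and $\sigma\in\F_q$, put
\[
\Gamma_\sigma(f)=\Bigl(\bigl(f^{h^j}\bmod Q\bigr)(\sigma)\Bigr)_{j=0}^{k-1}\in\F_q^k
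\qquad\text{and}\qquad
\Gamma(f)=\{(\sigma,\Gamma_\sigma(f))\mid \sigma\in\F_q\}.
\]
\begin{fact}[{\cite[Theorem 3.3]{guv}}]\label{fact: guv}
Every set $P$ of at most $h^k$ polynomials of degree less than $\ell$ satisfies
\[\Bigl|\bigcup_{f\in P}\Gamma(f)\Bigr|\geq\bigl(q-(\ell-1)(h-1)k\bigr)|P|.\]
\end{fact}
If $h$ is a power of the characteristic, then $f\mapsto f^h$ is additive, and so
\begin{equation}\label{eq: additive}
\Gamma_\sigma(f+g)=\Gamma_\sigma(f)+\Gamma_\sigma(g).
\end{equation}
We work in characteristic 3, where the fields and the polynomial $Q$ can be constructed in deterministic polynomial time~\cite{shoup}.

\section{Hardness of approximation}\label{sec: hardness}

We begin with an outline.
The starting point is a subset sum problem over $\F_3[X]$, for which a solution is a chain of partial sums $0=f_0,f_1,\ldots,f_\ell=b$.
The intended set of true inputs is the union of the sets $\Gamma(f_i)$.
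A dishonest set may be polynomially larger, but by expansion it still contains $\Gamma(f)$ for only polynomially many $f$.
The dynamic program for subset sum, restricted to those $f$, therefore has polynomially many states.

A monotone circuit cannot list these states, and it cannot afford a gate for every possible $f$.
Instead it has a gate for every possible value $f(r)$, where $r$ is a point of a large field.
This is sound whenever evaluation at $r$ separates the states that actually occur.
We run one copy of the dynamic program for every $r$.
All copies read the same inputs, so the states do not depend on $r$, and most copies are sound.

Let us now set this up.
We reduce from Positive 1-in-3-SAT, which is NP-complete~\cite{schaefer}.
An instance $\varphi$ is a list of clauses, each with three distinct variables, and it is satisfiable if some assignment makes exactly one variable of each clause true.
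Fix an integer constant $k\geq2$.
Let $\ell$ be the least power of 3 that is at least the number of variables, the number of clauses, and a sufficiently large constant; in particular $\ell\geq\max\{k,9\}$.
In $\F_3[X]$, let $b$ be the sum of $X^{j-1}$ over all clauses $j$.
For $1\leq i\leq\ell$, let $a_i$ be the sum of $X^{j-1}$ over the clauses $j$ that contain variable $i$, with $a_i=0$ if there is no such variable.
The only number in $\{0,1,2,3\}$ congruent to 1 modulo 3 is 1.
Hence
\begin{equation}\label{eq: subset sum}
\varphi\text{ is satisfiable}\iff \sum_{i=1}^{\ell}\beta_ia_i=b\ \text{ for some }\beta\in\{0,1\}^\ell.
\end{equation}
The \emph{partial sums} of $\beta$ are $f_i=\sum_{j\leq i}\beta_ja_j$, for $0\leq i\leq \ell$.

The parameters are
\[
h=\ell^k,\qquad q=\ell^{k+3},\qquad K=h^k,\qquad M=\ell^4K^2,\qquad B=(\ell+1)q.
\]
The first four are powers of 3.
Let $U=\F_q\times\F_q^k$ and $n=|U|$.
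Then
\begin{equation}\label{eq: sizes}
K=\ell^{k^2},\qquad n=\ell^{k^2+4k+3},\qquad \frac{K}{B+1}\geq\ell^{k^2-k-5}.
\end{equation}

Given $S\subseteq U$, call a polynomial $f\in\F_3[X]$ of degree less than $\ell$ \emph{heavy} if $|\Gamma(f)\cap S|\geq 2q/\ell$, and let $W(S)$ be the set of heavy polynomials.
In particular, $f$ is heavy if $\Gamma(f)\subseteq S$.
The next lemma is the usual list-recovery form of expansion.

\begin{lemma}\label{lem: heavy}
If $|S|\leq K$, then $|W(S)|<K$.
\end{lemma}
\begin{proof}
Suppose that $P$ is a set of $K$ heavy polynomials.
We have $(\ell-1)(h-1)k\leq\ell^2h=q/\ell$, so Fact~\ref{fact: guv} gives
\[
K(q-q/\ell)\leq\Bigl|\bigcup_{f\in P}\Gamma(f)\Bigr|\leq|S|+K(q-2q/\ell).
\]
Thus $|S|\geq Kq/\ell>K$.
\end{proof}

Next we define the circuit $\Phi$.
It has an input $x_{\sigma,z}$ for each $(\sigma,z)\in U$, and we identify the inputs with $U$.
Its gates are divided into $M$ \emph{blocks}, one for each $r\in\F_M$.
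A gate reads only inputs and gates of its own block.
Block $r$ contains a gate $\bot_r$ that computes the AND of all $n$ inputs and serves as the constant false.
For all $0\leq i\leq\ell$, $y\in\F_M$, and $(\sigma,z)\in U$, the block computes
\begin{align}
T_r(0,y,\sigma,z)&=\begin{cases}x_{\sigma,0}&\text{if $y=0$ and $z=0$,}\\ \bot_r&\text{otherwise,}\end{cases}\label{eq: T0}\\
A_r(i,y)&=\bigwedge_{\sigma\in\F_q}\ \bigvee_{z\in\F_q^k}\bigl(T_r(i,y,\sigma,z)\wedge x_{\sigma,z}\bigr),\label{eq: A}
\end{align}
and, for $i\geq1$,
\begin{equation}\label{eq: T}
\begin{split}
T_r(i,y,\sigma,z)=\bigvee_{\beta\in\{0,1\}}\Bigl(&A_r\bigl(i-1,\,y-\beta a_i(r)\bigr)\\
&\wedge\ T_r\bigl(i-1,\,y-\beta a_i(r),\,\sigma,\,z-\beta\Gamma_\sigma(a_i)\bigr)\Bigr).
\end{split}
\end{equation}
The \emph{output} of block $r$ is the gate $A_r(\ell,b(r))$.
Informally, $T_r(i,y,\sigma,z)$ says that the $i$th partial sum with value $y$ at $r$ has $\Gamma_\sigma$ equal to $z$, and $A_r(i,y)$ says that the whole encoding of this partial sum is present.
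The size of $\Phi$ is
\begin{equation}\label{eq: circuit size}
|\Phi|=O(\ell M^2n)=O\bigl(\ell^{5k^2+4k+12}\bigr),
\end{equation}
and $\Phi$ can be built in polynomial time because $k$ is constant.

\begin{lemma}\label{lem: circuit}
The circuit $\Phi$ has the following properties.
\begin{enumerate}[(i)]\itemsep=0pt
\item If $\varphi$ is satisfiable, then all $M$ outputs are true under some set of at most $B$ inputs.
\item If $\varphi$ is not satisfiable, then at most $M/\ell$ outputs are true under any set of at most $K$ nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $f_0,\ldots,f_\ell$ be the partial sums of a solution $\beta$ of~\eqref{eq: subset sum}, and let $S=\bigcup_i\Gamma(f_i)$.
Then $|S|\leq B$.
Fix $r$.
We check by induction on $i$ that $T_r(i,f_i(r),\sigma,\Gamma_\sigma(f_i))$ is true under $S$ for every $\sigma$.
By~\eqref{eq: A} and $\Gamma(f_i)\subseteq S$, this implies that $A_r(i,f_i(r))$ is true as well.
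The case $i=0$ follows from~\eqref{eq: T0}, since $(\sigma,0)\in\Gamma(0)$.
For the inductive step take the term $\beta=\beta_i$ in~\eqref{eq: T} and use~\eqref{eq: additive}.
As $f_\ell=b$, the output of block $r$ is true.

For (ii), let $F$ be a set of at most $K$ nodes, let $S=F\cap U$, and let $W=W(S)$.
Define sets of \emph{candidates} $C_i$ and \emph{survivors} $V_i$ by
\[
C_0=\{0\},\qquad V_i=C_i\cap W,\qquad C_{i}=V_{i-1}\cup(V_{i-1}+a_{i})\quad(i\geq1).
\]
These sets do not depend on $r$.
Every member of $C_i$ is a sum of a subset of $a_1,\ldots,a_i$, so $b\notin C_\ell$ by~\eqref{eq: subset sum}.
Lemma~\ref{lem: heavy} gives $|C_i\cup\{b\}|\leq2K$.

Call $r\in\F_M$ \emph{good} if block $r$ contains no gate of $F$ and the map $f\mapsto f(r)$ is injective on $C_i\cup\{b\}$ for every $i$.
Two distinct polynomials of degree less than $\ell$ agree at no more than $\ell-1$ points.
The number of points that are not good is therefore at most
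\[
K+(\ell+1)\binom{2K}{2}(\ell-1)\leq2\ell^2K^2\leq M/\ell.
\]
It suffices to show that the output of block $r$ is false when $r$ is good.
Fix a good $r$.
Every gate of its block is computed as usual, and $\bot_r$ is false because $|S|\leq K<n$.
We prove the following two statements by induction on $i$.
\begin{itemize}\itemsep=0pt
\item[$(\mathrm{T}_i)$] If $T_r(i,y,\sigma,z)$ is true, then some $f\in C_i$ has $f(r)=y$ and $\Gamma_\sigma(f)=z$.
\item[$(\mathrm{A}_i)$] If $A_r(i,y)$ is true, then some $f\in V_i$ has $f(r)=y$.
\end{itemize}
Statement $(\mathrm{T}_0)$ follows from~\eqref{eq: T0} with $f=0$.

Assume $(\mathrm{T}_i)$, and let $A_r(i,y)$ be true.
By~\eqref{eq: A}, for each $\sigma$ there is a candidate $f_\sigma\in C_i$ with $f_\sigma(r)=y$ and $(\sigma,\Gamma_\sigma(f_\sigma))\in S$.
Evaluation at $r$ is injective on $C_i$, so all of the $f_\sigma$ are the same polynomial $f$.
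Then $\Gamma(f)\subseteq S$, so $f\in C_i\cap W=V_i$.
This proves $(\mathrm{A}_i)$.

Now assume $(\mathrm{T}_{i-1})$ and $(\mathrm{A}_{i-1})$, and let $T_r(i,y,\sigma,z)$ be true.
Choose a $\beta$ whose term in~\eqref{eq: T} is true.
We obtain $g\in C_{i-1}$ and $g'\in V_{i-1}$ with
\[
g(r)=g'(r)=y-\beta a_i(r)\qquad\text{and}\qquad\Gamma_\sigma(g)=z-\beta\Gamma_\sigma(a_i).
\]
Injectivity on $C_{i-1}$ gives $g=g'\in V_{i-1}$.
Hence $f=g+\beta a_i$ lies in $C_i$.
It has $f(r)=y$ and, by~\eqref{eq: additive}, $\Gamma_\sigma(f)=z$.
This proves $(\mathrm{T}_i)$ and completes the induction.

If the output $A_r(\ell,b(r))$ were true, then $(\mathrm{A}_\ell)$ would give $f\in C_\ell$ with $f(r)=b(r)$.
Injectivity on $C_\ell\cup\{b\}$ would force $f=b$, contrary to $b\notin C_\ell$.
\end{proof}

It remains to turn the circuit into a network.
A node will be true when its vertex has been cut off from the source.

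\begin{theorem}\label{thm: hardness}
Let $0<\epsilon<1/5$.
Given an acyclic network $G$ with $N$ arcs and $\nu(G)>0$, and a budget $B$, it is NP-hard to distinguish between the following two cases.
\begin{enumerate}[(i)]\itemsep=0pt
\item Some set $R$ of at most $B$ arcs has $\nu(G-R)=0$.
\item Every set $R$ of at most $N^{1/5-\epsilon}B$ arcs has $\nu(G-R)\geq(1-\epsilon)\nu(G)$.
\end{enumerate}
If only $n$ designated arcs may be removed, then the same holds with $n^{1-\epsilon}$ in place of $N^{1/5-\epsilon}$.
\end{theorem}
\begin{proof}
The vertices of $G$ are $s$, $t$, and the nodes of $\Phi$.
The arcs are as follows.
\begin{center}
\begin{tabular}{l|l|c}
Node & Arcs & Capacity\\\hline
input $v$ & $s\to v$ & $\infty$\\
gate $g=g_1\wedge g_2$ & $g_1\to g$ and $g_2\to g$ & $\infty$\\
gate $g=g_1\vee g_2$ & $\{g_1,g_2\}\to g$ & $\infty$\\
output $o$ & $o\to t$ & 1
\end{tabular}
\end{center}
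The designated arcs are the $n$ arcs leaving $s$.
Clearly $\nu(G)\leq M$.

Suppose that $\varphi$ is satisfiable, and remove the arcs from $s$ to the inputs given by Lemma~\ref{lem: circuit}(i).
By induction along the circuit, every true node is unreachable.
This includes all outputs, so no flow reaches $t$.

Suppose that $\varphi$ is not satisfiable, and let $|R|\leq K$.
Evaluate $\Phi$ under the set $F$ of nodes that are heads of arcs in $R$.
A false node is not in $F$, so it keeps all of its entering arcs.
A false AND gate has a false argument, and a false OR gate has only false arguments.
By induction, every false node is reachable in $G-R$ through arcs of infinite capacity.
Each false output whose arc to $t$ remains can therefore contribute a unit of flow, and Lemma~\ref{lem: circuit}(ii) gives
\[\nu(G-R)\geq M-M/\ell-K\geq(1-2/\ell)M.\]
This is at least $(1-\epsilon)\nu(G)$ when $\ell\geq2/\epsilon$.
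All nodes are false under the empty set, so the same argument shows that $\nu(G)=M>0$ for every $\varphi$.

Finally, $N=O(|\Phi|)$.
By~\eqref{eq: sizes} and~\eqref{eq: circuit size}, the ratio $K/B$ exceeds both $N^{1/5-\epsilon}$ and $n^{1-\epsilon}$ once $k$ is large enough in terms of $\epsilon$.
\end{proof}

\begin{corollary}
Unless $\mathrm{P}=\mathrm{NP}$, no polynomial time algorithm for \hfi{} that spends at most $N^{1/5-\epsilon}B$ achieves any finite approximation ratio for the remaining flow, even when all costs are 1.
\end{corollary}

The slack in the theorem comes from the choice of $k$.
The honest attacker pays for about $\ell^{k}$ inputs, while the decoding remains sound up to $\ell^{k^2}$ inputs.

\section{An $n^{1-\epsilon}$ lower bound in ordinary digraphs}\label{sec: path}

In the \emph{Minimum Label Path} problem~\cite{hms} every arc of a graph carries one of $n$ labels, and the goal is to find an \st-path that uses the fewest distinct labels.
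One can think of the labels as sensors, each watching a set of arcs, and of an attacker who must disable enough sensors to open a route.
For directed acyclic graphs this is a special case of \mmsa{}.

A single path cannot branch over all $\sigma$ at every step as in~\eqref{eq: A}.
It can, however, keep track of a constant number of the values $\Gamma_\sigma$ at once.
This is enough, because Lemma~\ref{lem: heavy} also counts polynomials of which only a small part of the encoding is present.

\begin{theorem}\label{thm: path}
For every $\epsilon>0$, Minimum Label Path in directed acyclic graphs is NP-hard to approximate within $n^{1-\epsilon}$.
In particular, it is NP-hard to approximate within $N^c$ for some constant $c>0$, where $N$ is the number of arcs.
\end{theorem}
\begin{proof}
Keep the notation of Section~\ref{sec: hardness} and let $d=2k^2+4$.
For each $r\in\F_M$ and each $(\sigma_1,\ldots,\sigma_d)\in\F_q^d$ we build a layered graph.
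Its vertices are the tuples $(i,y,z_1,\ldots,z_d)$ with $0\leq i\leq\ell$, $y\in\F_M$, and $z_j\in\F_q^k$.
For $1\leq i\leq\ell$ and $\beta\in\{0,1\}$ it has an arc from $(i-1,y,z_1,\ldots,z_d)$ to
\[
\bigl(i,\ y+\beta a_i(r),\ z_1+\beta\Gamma_{\sigma_1}(a_i),\ \ldots,\ z_d+\beta\Gamma_{\sigma_d}(a_i)\bigr).
\]
Its entrance is the all-zero tuple.
Its exit is a new vertex with an arc from every tuple that has $i=\ell$ and $y=b(r)$.
Join all of these graphs in series between $s$ and $t$.
Then replace each tuple by a directed path of $d$ arcs with the labels $(\sigma_1,z_1),\ldots,(\sigma_d,z_d)\in U$, and give all other arcs one common extra label.

By~\eqref{eq: additive}, the paths through one layered graph correspond to the vectors $\beta\in\{0,1\}^\ell$ whose partial sums satisfy $f_\ell(r)=b(r)$.
Such a path uses the labels $(\sigma_j,\Gamma_{\sigma_j}(f_i))$ for all $i$ and $j$.
If $\varphi$ is satisfiable, we follow the same solution $\beta$ in every layered graph and use at most $B+1$ labels.

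Conversely, suppose that an \st-path uses a set $S\subseteq U$ of at most $K$ labels besides the extra one.
Let $W=W(S)$ and
\[
Y=\Bigl(\{0\}\cup\bigcup_{i=1}^\ell(W+a_i)\Bigr)\setminus W.
\]
Lemma~\ref{lem: heavy} gives $|W|<K$ and $|Y|\leq\ell K$.
Choose $\sigma_1,\ldots,\sigma_d$ independently and uniformly at random.
A polynomial $f\in Y$ is not heavy, so all $d$ pairs $(\sigma_j,\Gamma_{\sigma_j}(f))$ lie in $S$ with probability at most
\[(2/\ell)^d\leq\ell^{-d/2}=\frac{1}{\ell^2K}.\]
We can therefore fix the $\sigma_j$ so that this happens for no $f\in Y$.
Since $M>\ell K$, we can also fix $r$ with $f(r)\neq b(r)$ for all $f\in W\setminus\{b\}$.

Let $f_0,\ldots,f_\ell$ be the partial sums along the path in the layered graph for this choice.
If one of them were outside $W$, then the first such would lie in $Y$, and the path would use a label of $U\setminus S$.
Hence $f_\ell\in W$.
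Together with $f_\ell(r)=b(r)$ this gives $f_\ell=b$, so $\varphi$ is satisfiable.

There are $|U|+1$ labels and the gap is at least $K/(B+1)$, so the first claim follows from~\eqref{eq: sizes} for large $k$.
For the second, fix $k=4$ and note that the graph has size $\ell^{O(1)}$ while the gap is at least $\ell$.
\end{proof}

\section{Variants of \hfi{}}\label{sec: variants}

In the min-cost variant of \hfi{} the attacker must stop the flow as cheaply as possible.
For ordinary networks this is the minimum cut problem, whereas Theorem~\ref{thm: hardness} shows that with two tails it is NP-hard to approximate within $N^{1/5-\epsilon}$.
The problem is better known in two logical forms.
One is \mmsa{}.
The other is \emph{Minimum Horn Deletion}, which asks for the fewest clauses whose deletion makes a Horn formula satisfiable.
It is complete for one of the classes in the classification of Boolean minimization problems by Khanna, Sudan, Trevisan, and Williamson~\cite{kstw}.

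\begin{corollary}\label{cor: mmsa}
For every $\epsilon>0$, \mmsa{} on circuits with $n$ inputs and size $N$ is NP-hard to approximate within $\max\{n^{1-\epsilon},N^{1/5-\epsilon}\}$.
Unweighted Minimum Horn Deletion with $N$ clauses, each of at most three literals, is NP-hard to approximate within $N^{1/5-\epsilon}$.
\end{corollary}
\begin{proof}
For \mmsa{}, take the AND of the outputs of $\Phi$ and apply Lemma~\ref{lem: circuit}.
For Minimum Horn Deletion, write a clause for every arc of the network in Theorem~\ref{thm: hardness}, saying that its tails together imply its head.
Substitute true for $s$ and false for $t$.
The clauses that remain after deleting a set $R$ are satisfiable exactly when $t$ is unreachable in $G-R$, that is, when $\nu(G-R)=0$.
\end{proof}

Failures can also spread in an ordinary undirected graph.
In \emph{Target Set Selection} each vertex has a threshold.
A set of seeds is active at the start, and a vertex becomes active once the number of its active neighbors reaches its threshold.
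The goal is to activate every vertex with the fewest seeds.
We simulate the wires of $\Phi$ with a standard one-way gadget, as in~\cite{chen}.

\begin{theorem}\label{thm: tss}
For every $\epsilon>0$, Target Set Selection in undirected graphs with $N$ vertices is NP-hard to approximate within $N^{1/5-\epsilon}$.
\end{theorem}
\begin{proof}
A \emph{link} from $v$ to $w$ consists of three new vertices $p_1,p_2,p_3$, with thresholds $1,1,2$, and the edges $vp_1$, $vp_2$, $p_1p_3$, $p_2p_3$, and $p_3w$.
Take a vertex for every node of $\Phi$.
Add a link to every gate from each of its two arguments, and a link from every output to every input.
AND gates have threshold 2, OR gates have threshold 1, and inputs have threshold $M$.
There are $O(|\Phi|+Mn)$ vertices, which is within the bound~\eqref{eq: circuit size}.

If $\varphi$ is satisfiable, seed the inputs from Lemma~\ref{lem: circuit}(i).
All outputs become active, and then so do all inputs.
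Every gate is true when all inputs are, so the whole graph becomes active.

Suppose that $\varphi$ is not satisfiable and that there are at most $K$ seeds.
Let $F$ consist of the seeded nodes and the starting nodes of the links that contain a seed, so that $|F|\leq K$.
Let $Z$ consist of the nodes that are true under $F$, together with the three new vertices of every link that starts at such a node.
Then $Z$ contains all seeds, and by Lemma~\ref{lem: circuit}(ii) it misses an output.
We claim that every vertex outside $Z$ has fewer neighbors in $Z$ than its threshold.
In a link that starts at a false node, $p_1$ and $p_2$ have no neighbor in $Z$, and $p_3$ has at most one.
A false node has one neighbor in $Z$ for each link that enters it from a true node, and no others.
This number is at most 1 for an AND gate, 0 for an OR gate, and less than $M$ for an input.
The claim follows, and so the active set never leaves $Z$.
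The gap is at least $K/B$, as before.
\end{proof}

Our last variant brings us back to dense subgraphs.
Amini et al.~\cite{amini} studied the problem of finding a nonempty subgraph of minimum degree at least 3 with the fewest vertices, and they showed that it has no constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$.

\begin{theorem}\label{thm: degree}
For every $\epsilon>0$, the smallest subgraph of minimum degree at least 3 in a graph with $N$ vertices is NP-hard to approximate within $N^{1/6-\epsilon}$.
\end{theorem}
\begin{proof}
Add to $\Phi$ the AND of its outputs and call the final gate the root.
For each node take a prism, that is, an inner and an outer cycle of equal length with corresponding vertices joined.
To let a node $v$ \emph{demand} a set of one or two nodes, subdivide an outer edge of the prism of $v$, and join the new \emph{demand vertex} to an outer vertex of the prism of each node in the set.
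Call those outer vertices \emph{ports}.
An AND gate demands each of its arguments separately, an OR gate demands the set of its two arguments, and every input demands the root.

We make the prisms long enough that each port is used once and no two ports or demand vertices of the same prism are adjacent.
The prisms of the gates need $O(|\Phi|)$ vertices in total.
We give the prism of every input the same number $D=O(|\Phi|)$ of vertices, where $D$ is at least this total.
The graph then has $N=O(n|\Phi|)=\ell^{6k^2+O(k)}$ vertices.

If $\varphi$ is satisfiable, take the prisms of the nodes that are true under the inputs from Lemma~\ref{lem: circuit}(i).
They induce a subgraph of minimum degree at least 3 with at most $(B+1)D$ vertices.

Conversely, let $H$ be a nonempty subgraph of minimum degree at least 3.
Call a vertex \emph{plain} if it is neither a port nor a demand vertex.
A plain vertex has degree exactly 3, so if it is in $H$ then so are its neighbors.
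Any other vertex has at most two neighbors outside its prism and only plain neighbors inside, so if it is in $H$ then so is a plain vertex of the same prism.
The plain vertices of a prism are connected through the inner cycle, and every other vertex of the prism is adjacent to one of them.
Thus $H$ contains all vertices of every prism that it meets.
Call the corresponding nodes \emph{chosen}.

A demand vertex has only two neighbors in its own prism, so every set demanded by a chosen node contains a chosen node.
Following demands from any chosen node leads to an input and then to the root.
By induction along the circuit, every chosen node is true under the set of chosen inputs.
In particular the root is true.
If $\varphi$ is not satisfiable, then Lemma~\ref{lem: circuit}(ii) shows that more than $K$ inputs are chosen, and $H$ has more than $KD$ vertices.
The gap $K/(B+1)$ exceeds $N^{1/6-\epsilon}$ for large $k$.
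\end{proof}

We close by noting why the method stops short of \dks{}.
The proof of Theorem~\ref{thm: degree} needs the degree condition at every vertex, so that a demand is passed through all $\ell$ stages of the dynamic program.
A bound on the average degree that holds only up to a large factor does not enforce this.
For a related reason, our circuits have large depth, and the results do not apply to monotone formulas.

\end{document}
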